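\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator{\CHur}{CHur}
\DeclareMathOperator{\vol}{vol}
\newcommand\FF{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\HH{\mathrm{H}}
\newcommand\bn{\mathbf{n}}
\newcommand\bchi{\boldsymbol{\chi}}
\newcommand\tG{\widetilde{G}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cT{\mathcal{T}}
\newcommand\cX{\mathcal{X}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
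\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation and conventions}
\newtheorem*{outline}{Outline of the paper}

\title[Galois extensions with arbitrary local conditions]{Galois extensions of $\FF_q(t)$ with arbitrary local conditions, and the Hasse norm principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite group and let $q$ be a fixed large prime power coprime to $|G|$. We count $G$-extensions of $\FF_q(t)$ under a condition at every ramified place. The conditions may be chosen separately at each place, subject only to a lower bound on their density. We show that the count is given by the mass of the local data that satisfy Artin reciprocity and one further law, which comes from the Schur multiplier. We also show that a finite simple group is a Galois group unramified outside any set of places with divergent reciprocal sum, with all its ramified completions dictated in advance. For every $G$, we find how often the Hasse norm principle fails when ramification is confined to an arbitrary set of positive density. The proofs rest on a bilinear estimate for Hurwitz spaces.
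\end{abstract}

\maketitle

\section{Introduction}

Let $L/K$ be a Galois extension of global fields with group $G$. The \emph{Hasse norm principle} holds for $L/K$ if each element of $K^\times$ that is the norm of an id\`ele of $L$ is the norm of an element of $L^\times$. By a theorem of Tate \cite[p.~198]{CF}, this happens exactly when
\begin{equation}\label{eq:tate}
\ker\Big(\HH^3(G,\ZZ)\to\prod_v \HH^3(D_v,\ZZ)\Big)
\end{equation}
vanishes, where the $D_v$ are the decomposition groups. Only the ramified places matter, but any place may ramify. So to find out how often the principle holds, one has to count $G$-extensions under a condition at every place at once. The same problem arises if one asks for extensions unramified outside a given infinite set. The Malle--Bhargava principle \cite{Bha}, as refined by Loughran and Santens \cite{LS}, predicts such counts from local masses.

Over number fields, counts with infinitely many conditions are available for abelian groups \cite{FLN18,FLN22,Tav} and for some non-abelian groups, such as $S_4$ and $S_5$ \cite{NV}. Over $\FF_q(t)$ one can use Hurwitz spaces, as proposed by Ellenberg and Venkatesh \cite{EV}. Landesman and Levy \cite{LL1,LL2} proved homological stability for these spaces and deduced the order of magnitude in Malle's conjecture for fixed large $q$. Santens found the leading constant (see \cite[\S7]{LS}). Ellenberg and Shusterman \cite{ES} averaged particular arithmetic functions of the conductor, including the M\"obius function and the indicator function of the primes; see also \cite{Ma}. Deopurkar, Newton, Thatte and Winter \cite{DNTW} decorated a Hurwitz space so as to impose a condition on residue degrees at all ramified places. They showed that, in the limit $q\to\infty$, the Hasse norm principle fails for a proportion $O(n^{-1/3})$ of the $A_4$-quartic extensions with $n$ branch points. In each of these function field results, the condition imposed is of geometric origin.

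In this paper we allow conditions with no such structure, for every finite group and for fixed $q$. From now on $K=\FF_q(t)$, with $q$ coprime to $|G|$. Let $\Gamma$ be the absolute Galois group of $K$, let $\Gamma_v\subset\Gamma$ be that of $K_v$, and put $q_v=q^{\deg v}$. A \emph{$G$-extension} is a continuous homomorphism $\phi\colon\Gamma\to G$ that remains surjective over $\overline\FF_q(t)$.

A homomorphism $\phi_v\colon\Gamma_v\to G$ is given by the images $x$ of a generator of tame inertia and $y$ of a Frobenius, which satisfy $yxy^{-1}=x^{q_v}$. Its \emph{type} is the smallest subset of $G$ that contains $x$ and is stable under conjugation and $q$th powers. The \emph{degree} of a family $(\phi_v)_v$ is the vector $\bn=(n_c)$, indexed by the types $c\ne\{1\}$, in which $n_c$ is the total degree of the places of type $c$. We put $n=\sum n_c$. Counting with one invariant for each type follows \cite{EV,Gun}.

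Let $S$ be a finite set of places containing $\infty$. A \emph{specification} $\Sigma$ is any family of conjugation-invariant subsets $\Sigma_v\subset\Hom(\Gamma_v,G)$ such that, for $v\notin S$, the set $\Sigma_v$ contains all unramified homomorphisms. Let $N(\bn,\Sigma)$ be the number of $G$-extensions of degree $\bn$ with $\phi|_{\Gamma_v}\in\Sigma_v$ for every $v$. Put
\[
L_c(X)=\sum_{\deg v\le X}\frac{|\{\phi_v\in\Sigma_v\text{ of type }c\}|}{|G|\,q_v},
\qquad
E(\bn,\Sigma)=q^n\prod_c\frac{\exp L_c(n_c)}{1+n_c}.
\]
The second quantity is the expected order of magnitude of $N(\bn,\Sigma)$. We call a type $c$ \emph{$\kappa$-dense} if $L_c(X')-L_c(X)\ge\kappa\log(X'/X)-1/\kappa$ whenever $1\le X\le X'$.

The completions of a $G$-extension satisfy two reciprocity laws. First, their images in $A=G/G'$ come from a global homomorphism $\psi\colon\Gamma\to A$. For the second, fix a Schur cover $\tG\to G$, with kernel $M=\HH_2(G,\ZZ)$, and use lifts of $x$ and $y$ to define
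\begin{equation}\label{eq:omega}
\omega(\phi_v)=\tilde y\tilde x\tilde y^{-1}\tilde x^{-q_v}\in M/M^{q-1}.
\end{equation}
Then $\prod_v\omega(\phi_v)=1$. Write $h(G)=|M/M^{q-1}|$. Given $\psi$, give each lift of $\psi|_{\Gamma_v}$ to $G$ the mass $1/|G'|$, let $\vol$ be the product measure, and put
\[
N^{\rm loc}(\bn,\Sigma)=|G'|\,\frac{h(G)}{h(A)}\sum_{\psi\colon\Gamma\to A}
\vol\Big\{(\phi_v)\in\prod_v\Sigma_v\text{ of degree }\bn\text{ lifting }\psi\ \Big|\ \prod_v\omega(\phi_v)=1\Big\}.
\]
Our main result says that these two laws account for the count, whatever the specification.

\begin{theorem}\label{thm:main}
For every finite group $G$ there is a constant $q_0$ with the following property. Let $q\ge q_0$ be coprime to $|G|$, let $\Sigma$ be a specification, and let $0<\kappa\le1/2$. Suppose that the $\kappa$-dense types $c$ with $n_c\ge n^\kappa$ generate $G$. Then
\[
N(\bn,\Sigma)=N^{\rm loc}(\bn,\Sigma)+O\big(E(\bn,\Sigma)\,n^{-\kappa^2/4}\big).
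\]
The implied constant depends only on $G$, $q$, $S$ and $\kappa$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The main term is at most $E(\bn,\Sigma)(\log n)^{O(1)}$. It can vanish, for example for reasons of parity. If the $\Sigma_v$ with $v\in S$ contain the trivial homomorphism, then on average over $\bn$ it is at least $E(\bn,\Sigma)(\log n)^{-O(1)}$, so it dominates the error. See Lemma~\ref{lem:sieve} and Proposition~\ref{prop:lower}.
\item If $G$ is perfect, then $N^{\rm loc}(\bn,\Sigma)$ is the coefficient of $\prod u_c^{n_c}$ in the finite sum of Euler products
\[
|G|\sum_{\beta\colon M/M^{q-1}\to\CC^\times}\ \prod_v\ \frac1{|G|}\sum_{\phi_v\in\Sigma_v}\beta(\omega(\phi_v))\,u_{{\rm type}(\phi_v)}^{\deg v},\qquad u_{\{1\}}=1.
\]
For general $G$, the theorem reduces the count to a sum over abelian extensions. For abelian $G$ it is a tautology.
\item If $G$ is simple and all types are $\kappa$-dense, then every $\bn$ with $n$ large is allowed. Summing over $\bn$ then gives the count by conductor or by discriminant.
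\item Arbitrary conditions on the \emph{unramified} behaviour at infinitely many places cannot be allowed, since they can exclude the extensions one at a time; compare \cite{Alb}.
\end{enumerate}
\end{remark}

For existence alone, the set of places at which ramification is allowed can be much thinner.

\begin{theorem}\label{thm:exist}
Let $G$ and $q$ be as in Theorem~\ref{thm:main}. There is an $\epsilon>0$, depending only on $G$, with the following property. Let $T$ be a set of places, and for each $v\in T$ prescribe a ramified $\phi_v\colon\Gamma_v\to G$. Suppose that, for infinitely many $d$, the types prescribed at $q^{(1-\epsilon)d}$ or more places of degree $d$ generate $G$. Then there are infinitely many $G$-extensions that split completely at $S$, are unramified outside $T$, and are conjugate to $\phi_v$ at every place $v$ where they ramify. Their number of ramified places can be bounded in terms of $G$.
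\end{theorem}

If $G$ is simple, the hypothesis holds for every $T$ with $\sum_{v\in T}1/q_v=\infty$ and every choice of the $\phi_v$. In contrast with the Grunwald problem, there is no auxiliary place at which the extension may ramify freely.

We now return to the Hasse norm principle. For $\beta\in\HH^3(G,\ZZ)$, let $\Delta(\beta)$ be the mean value of the periodic function
\[
d\longmapsto\frac1{|G|}\,\big|\{(x,y)\in G^2\mid yxy^{-1}=x^{q^d},\ \beta|_{\langle x,y\rangle}\ne0\}\big|.
\]
Put $e=4|\tG|\,\varphi(|\tG|)$, where $\varphi$ is Euler's function.

\begin{corollary}\label{cor:hnp}
Let $G$ and $q$ be as in Theorem~\ref{thm:main}. Let $T$ be any set containing $(\tau+o(1))q^d/d$ places of each degree $d$, where $\tau>0$. Let $n\to\infty$, with all $n_c$ divisible by $e$ and $n_c\gg n$. Among the $G$-extensions of degree $\bn$ unramified outside $T$, the proportion for which $\beta$ lies in \eqref{eq:tate} is
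\[ n^{-\tau\Delta(\beta)+o(1)}. \]
Thus the Hasse norm principle holds for $100\%$ of these extensions if $\Delta(\beta)>0$ for all $\beta\ne0$, and for none of them otherwise.
\end{corollary}

For $G=A_4$ there is one non-zero $\beta$. The pairs counted are the six that generate $V_4$, so $\Delta(\beta)=1/2$. An $A_4$-quartic satisfies the Hasse norm principle exactly when its Galois closure does \cite[proof of Lemma~2.1]{DNTW}. So the proportion of failures among the $A_4$-quartics of degree $\bn$ unramified outside $T$ is $n^{-\tau/2+o(1)}$.

No variety parametrises the extensions that satisfy an arbitrary specification. What a specification does provide is a multiplicative weight, and such weights can be removed by the Cauchy--Schwarz inequality. This principle goes back to Daboussi, Montgomery--Vaughan and K\'atai \cite{MV,Kat}. Here it leads to a count of quadruples of covers with matching completions, which is a point count on the Hurwitz space of a finite rack. The theorems of Landesman and Levy then reduce the problem to a question about monodromy; they are used in a related way in \cite{ES}. We answer that question in Proposition~\ref{prop:three}. Divide the branch points into three large groups. Then every part of the Hurwitz local system that is unramified where different groups collide is explained by reciprocity. The largeness of $q$ is needed to control unstable cohomology, and we prove nothing for small $q$ or over number fields.

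\begin{outline}
Section~\ref{sec:prelim} sets up local data and recalls homological stability. In Section~\ref{sec:hurwitz} we introduce the Hurwitz space of covers with marked completions, and a model for its point counts. We compute its monodromy in Section~\ref{sec:comp} and prove the bilinear estimate in Section~\ref{sec:cs}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and the other two results in Section~\ref{sec:apps}.
\end{outline}

\begin{notation}
A bar over an element of $G$, or over a homomorphism to $G$, denotes its image in $A$. We fix a basis $\xi_1,\dots,\xi_r$ of $\Hom(A,\{\pm1\})$. We write $\Conf_n$ and $\PConf_n$ for the unordered and ordered configuration spaces of $\mathbb A^1$, and $B_n$ and $P_n$ for the braid and pure braid groups. The standard generator of $P_n$ that encircles $t_i=t_j$ is $\gamma_{ij}$. We fix a prime $\ell\nmid q$ and an isomorphism $\overline\QQ_\ell\cong\CC$. The letter $C$ denotes a constant that depends only on $G$ and may change from line to line. Implied constants never depend on $\Sigma$ or $\bn$.
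\end{notation}

\section{Preliminaries}\label{sec:prelim}

\subsection{Local conditions}

Fix a compatible system $(\zeta_k)$ of primitive roots of unity in $\overline\FF_q$. For each place $v$, choose a geometric point $b$ above it, and put $z=t-b$, or $z=1/t$ if $v=\infty$. The tame quotient of $\Gamma_v$ is generated by the inertia element $z^{1/k}\mapsto\zeta_kz^{1/k}$ and the Frobenius that fixes all $z^{1/k}$. The pair $(x_v,y_v)$ attached to $\phi_v$ consists of the images of these two elements.

A \emph{datum} $m$ is a finite set $|m|$ of finite places together with a homomorphism $\phi_v\colon\Gamma_v\to G$, possibly unramified, for each $v\in|m|$. The pairs $(v,\phi_v)$ are the \emph{components} of $m$. We write $\#m$ for their number and put
\[ \mu(m)=|G|^{-\#m}. \]
The degree of a datum is defined as in the introduction, with an extra entry for the type $\{1\}$. It is \emph{$\lambda$-rich} if the types $c$ with $n_c\ge\lambda$ generate $G$. We write $mm'$ for the union of two data with disjoint supports. Any function of $mm'$ is taken to be zero if the supports meet.

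We will use a standard bound for multiplicative functions (compare \cite[Chapter~0]{HT}).

\begin{lemma}\label{lem:mass}
Let $g$ be a function on places with $0\le g\le B$. Then, summing over the sets $V$ of finite places of total degree $k$,
\[ \sum_V\prod_{v\in V}g(v)\ll_B\frac{q^k}{1+k}\exp\Big(\sum_{\deg v\le k}\frac{g(v)}{q_v}\Big). \]
In particular, the sum of $\mu(m)B^{\#m}$ over the data of total degree $n$ is $\ll q^n(1+n)^{O(1)}$.
\end{lemma}

\begin{proof}
We may assume $k\ge1$. Multiply by $k=\sum_{v\in V}\deg v$, and sum over $v$ with $V'=V\setminus\{v\}$ fixed. There are at most $q^d/d$ finite places of degree $d$. So the result is at most $Bq^k\sum_{V'}\prod_{v\in V'}g(v)/q_v$, which gives the bound.
\end{proof}

\subsection{Homological stability}

Let $\Lambda$ be a finite group. Let $Q$ be a finite $\Lambda$-set with a map $\partial\colon Q\to\Lambda$ such that $\partial(gu)=g\,\partial(u)g^{-1}$. Then $Q$ is a rack under $u\triangleright u'=\partial u\cdot u'$, and $B_n$ acts on the set $Q^n$ of \emph{words} by the moves
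\begin{equation}\label{eq:move}
(u,u')\longmapsto(\partial u\cdot u',\,u).
\end{equation}
The \emph{components} of a rack are its orbits under its own action. Suppose these are $Q_1,\dots,Q_k$. Let $\CHur^Q_{n_1,\dots,n_k}$ be the covering of $\Conf_n(\CC)$ given by the words that generate the rack and have $n_j$ letters in $Q_j$. Let $Q/Q_1$ be the rack of orbits under the action of $Q_1$.

\begin{theorem}[Landesman--Levy]\label{thm:LL}
For every finite rack $Q$ there are constants $I$ and $J$ such that the following hold whenever $n_1>Ii+J$.
\begin{enumerate}
\item $\HH_i(\CHur^Q_{n_1,n_2,\dots,n_k},\QQ)\cong\HH_i(\CHur^Q_{n_1+1,n_2,\dots,n_k},\QQ)$.
\item If a connected component $Z$ of $\CHur^Q_{n_1,\dots,n_k}$ maps to the connected component $Z'$ of $\CHur^{Q/Q_1}_{n_1,\dots,n_k}$, then $\HH_i(Z,\QQ)\to\HH_i(Z',\QQ)$ is an isomorphism.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite[Theorem~1.4.1]{LL1} and \cite[Theorem~1.4.6]{LL2}.
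\end{proof}

For a word $w$, let $\Lambda_w$ be the group generated by the images of its letters under $\partial$. Call $w$ \emph{$\lambda$-saturated} if $\Lambda_w$ is generated by the sets $\partial(O)$, where $O$ runs over the $\Lambda_w$-orbits in $Q$ that contain at least $\lambda$ of the letters of $w$, counted with multiplicity.

\begin{lemma}\label{lem:vanish}
There is a constant $C_Q$ such that every $B_n$-subrepresentation $V\subset\CC[Q^n]$ has the following properties.
\begin{enumerate}
\item $\dim\HH^i(B_n,V)\le(1+n)^{C_Q}C_Q^{i+1}$ for all $i$.
\item If $V$ is supported on $\lambda$-saturated words and $V^{P_n}=0$, then $\HH^i(B_n,V)=0$ for $i<\lambda/C_Q-C_Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The representation $V$ is a direct summand of $\CC[Q^n]$. Sort the words by the subrack they generate and by their multiplicities in its components. There are at most $2^{|Q|}(1+n)^{|Q|}$ possibilities. In each case, Theorem~\ref{thm:LL}(1), applied to each component in turn, reduces the calculation of $\HH^i$ to words of length $k=O(i+1)$. The group $B_k$ has a classifying space with at most $2^k$ cells, so the dimension is at most $(2|Q|)^k$. This proves (1).

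Let $Z$ be the braid orbit of a $\lambda$-saturated word $w$. The components of the subrack generated by $w$ are $\Lambda_w$-orbits. Taking the quotient successively by those of multiplicity at least $\lambda$ leaves the trivial rack on the set of components. Its Hurwitz space is a coloured configuration space, which corresponds to a $B_n$-set $Z'$ on which $P_n$ acts trivially. By Theorem~\ref{thm:LL}(2), the inclusion $\CC[Z']\subset\CC[Z]$ is an isomorphism on $\HH^i$ in the stated range. So its orthogonal complement has no cohomology there. Since $V^{P_n}=0$, the representation $V$ lies in the sum of these complements.
\end{proof}

\section{Hurwitz spaces and reciprocity laws}\label{sec:hurwitz}

Fix $\phi_\infty\colon\Gamma_\infty\to G$, and let $H$ be either $G$ or $A$. We write $\phi_v^H$ for the composite of $\phi_v$ with $G\to H$. For a datum $m$, let $a_H(m)$ be the number of pairs $(\phi,(h_v)_{v\in|m|})$ such that
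\begin{enumerate}
\item $\phi$ is an $H$-extension, unramified outside $|m|\cup\{\infty\}$, with $\phi|_{\Gamma_\infty}=\phi^H_\infty$;
\item $h_v\in H$ and $\phi|_{\Gamma_v}=h_v\phi_v^Hh_v^{-1}$ for each $v\in|m|$.
\end{enumerate}
In this section we realise $a_H$ as a trace function and write down a model for it.

Let $G(-1)$ be the finite \'etale scheme of homomorphisms from the tame inertia group to $G$. A $G$-torsor on a punctured formal disc is determined by its fibre at the tangential base point given by $z$, together with the action of inertia. Hence
\[ \cX_n=\big[(\PConf_n\times G(-1)^n)/(G^n\rtimes S_n)\big] \]
is the stack of reduced divisors $D\subset\mathbb A^1$ of degree $n$ with a $G$-torsor on the punctured formal neighbourhood of $D$. Summing over $\cX_n(\FF_q)$ with the usual groupoid weights is the same as summing over the data of total degree $n$ with the weight $\mu$.

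Let $\cH_H\to\cX_n$ classify geometrically connected $H$-covers of $\PP^1$, unramified outside $D\cup\{\infty\}$, together with identifications with the given local torsors (pushed out to $H$) along $D$ and with $\phi^H_\infty$ at infinity. The identification at infinity removes all automorphisms. Covers of order prime to $q$ deform uniquely with their branch points and have good reduction \cite[XIII]{SGA1}, \cite{Wew}. So this morphism is finite \'etale. Let $\cA_H$ be the direct image of the constant sheaf. Its trace function is $a_H$.

Call $m$ \emph{balanced} if
\begin{equation}\label{eq:balanced}
\prod_{v\in|m|\cup\{\infty\}}\bar x_v^{\,(q_v-1)/(q-1)}=1.
\end{equation}
The left side is the product in $A$ of the inertia generators at all the geometric points. So the geometric fibre $Y_m$ of $\cH_H$ over $m$ is empty unless $m$ is balanced. Suppose that it is balanced. We attach two kinds of invariants to the points of $Y_m$.

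First, there is a unique $A$-cover of $\PP^1_{\overline\FF_q}$ with the given inertia and an identification with $\bar\phi_\infty$ at infinity. By uniqueness it descends to a homomorphism $\psi\colon\Gamma\to A$. For $v\in|m|$, the homomorphism $\psi|_{\Gamma_v}\bar\phi_v^{-1}$ is unramified; let $f_v\in A$ be its value at Frobenius. At a geometric point $b$ above $v$, the isomorphisms between $\psi$ and the abelianised local torsor form an $A$-torsor $\cT_b$. The Frobenius of $v$ acts on it by $f_v^{\pm1}$. Every point of $Y_m$ gives a point of every $\cT_b$.

For the second invariant take $H=G$; the case $H=A$ is the same, with a Schur cover of $A$. At each geometric point of $D\cup\{\infty\}$, the lifts of inertia from $G(-1)$ to $\tG(-1)$ form an $M(-1)$-torsor. Let $\cT_m$ be the contracted product of these torsors. The prime-to-$q$ fundamental group of $\mathbb A^1_{\overline\FF_q}\setminus D$ is free, so a cover in $Y_m$ lifts to a $\tG$-cover. The inertia of the lift gives a point of $\cT_m$. Two lifts differ by an $M$-cover, whose inertia generators have trivial product. So we get a canonical, and hence Frobenius-equivariant, map $Y_m\to\cT_m$. This is a form of the lifting invariant \cite{FV,Woo}.

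The Frobenius of $v$ sends a lift $\tilde x$ to $(\tilde y\tilde x\tilde y^{-1})^{1/q_v}$. It follows that the class of $\cT_m$ in $\HH^1(\FF_q,M(-1))=M/M^{q-1}$ is, up to inversion,
\[ \omega_G(m)=\omega(\phi_\infty)\prod_{v\in|m|}\omega(\phi_v). \]
Thus $\cT_m$ has $h(G)$ rational points if $\omega_G(m)=1$, and none otherwise.

We can now define the model. It depends on an integer $s\ge1$. For balanced $m$, let $\varepsilon_k(m)$ be the product of the signs $\xi_k(f_v)$ over the $v\in|m|$ with $\xi_k(x_v)=-1$, and put
\begin{equation}\label{eq:model}
b_H(m)=h(H)\,\mathbf 1_{\omega_H(m)=1}\prod_{k=1}^r\big(1+\varepsilon_k(m)\big)\sum_{\substack{W\subset|m|\\ \deg W\le s}}\ \prod_{v\in W}\big(|A|\,\mathbf 1_{f_v=1}-1\big).
\end{equation}
If $m$ is not balanced, put $b_H(m)=0$.

\begin{lemma}\label{lem:model}
We have $b_H(m)\ll|A|^{|\{v\in|m|\,:\,\deg v\le s\}|}$ and
\[ b_G(m)=\frac{h(G)}{h(A)}\,\mathbf 1_{\omega_G(m)=1}\,b_A(m). \]
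\end{lemma}

\begin{proof}
The bound is clear. For the identity, we must show that $\omega_G(m)=1$ implies $\omega_A(m)=1$ when $m$ is balanced. Formula \eqref{eq:omega} defines an invariant of $m$ in $Z/Z^{q-1}$ for every central extension of $G$ by a finite abelian group $Z$. This invariant is additive in the class of the extension and natural in $Z$. By the universal coefficient theorem, every class is the sum of a pushout of $\tG$ and the pullback of an abelian extension of $A$. For the latter, the invariant is the $(1-q)$th power of $\prod\tilde x_v^{(q_v-1)/(q-1)}$, and this product lies in $Z$ by \eqref{eq:balanced}. So if $\omega_G(m)=1$, the invariant is trivial for every central extension. Apply this to the pullback of the Schur cover of $A$.
\end{proof}

We end with the topological description. Fix inertia elements $x_1,\dots,x_n$, regarded in $H$, and pull $\cH_H$ back to the corresponding copy of $\PConf_n$ over $\overline\FF_q$. This cover lifts to the Witt vectors. Over $\CC$ it corresponds to the $P_n$-set
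\begin{equation}\label{eq:Y}
Y=\{(h_1,\dots,h_n)\in H^n\mid\text{the }g_i=h_ix_ih_i^{-1}\text{ generate }H,\ g_1\cdots g_n=x_\infty^{-1}\},
\end{equation}
where braids act on the letters $(h_i,x_i)$ by \eqref{eq:move}, with $\partial(h,x)=hxh^{-1}$ and $g\cdot(h,x)=(gh,x)$. In these coordinates, the point of $\cT_b$ at the $i$th branch point is $\bar h_i$. The point of $\cT_m$ is $\prod\tilde h_i\tilde x_i\tilde h_i^{-1}$, for fixed lifts $\tilde x_i$.

The space $\PConf_n$ has a smooth compactification over $\ZZ$ whose boundary has relative normal crossings. So a finite \'etale cover of $\PConf_n$ or $\Conf_n$ over the Witt vectors of $\overline\FF_q$ is tame. Its two geometric fibres have the same monodromy group, the same inertia along the diagonals, and equivariantly isomorphic cohomology; see \cite[XIII]{SGA1} and \cite[Proposition~7.7]{EVW}. We use this comparison without further comment.

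\section{Connected components of the Hurwitz spaces}\label{sec:comp}

In this section we study the representation $\CC[Y]$ of $P_n$. The arguments apply to any finite group, so we write $G$ in place of $H$ until Corollary~\ref{cor:trace}.

We begin with a version of the Conway--Parker theorem for marked covers. The proof follows the method of \cite[Appendix]{FV} and \cite{Woo}. Let $(x_c)_{c\in\cC}$ be a finite family of elements of $G$, with lifts $\tilde x_c\in\tG$. Take $Q=G\times\cC$, with $G$ acting by left multiplication and $\partial(h,c)=hx_ch^{-1}$. Put $\tilde\partial(h,c)=\tilde h\tilde x_c\tilde h^{-1}$, and extend $\partial$ and $\tilde\partial$ multiplicatively to words. A word is \emph{generating} if the images of its letters generate $G$.

\begin{lemma}\label{lem:CP}
There is an $n_0$ with the following property. Suppose that the conjugates of the $x_c$ with $n_c\ge n_0$ generate $G$. Then $\tilde\partial$ is a bijection from the set of braid orbits of generating words with multiplicities $(n_c)$ to the fibre of $\tG\to A$ over $\prod\bar x_c^{\,n_c}$.
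\end{lemma}

\begin{proof}
The braid orbits form a monoid, with generators $Q$ and relations $uu'=(\partial u\cdot u')u$. Each $u^e$ is central, and $u'u^e=(\partial u'\cdot u)^eu'$. So if $w$ is generating, then $u^ew$ depends only on $w$ and on the label $c$ of $u$. Call it $U_cw$.

If $n_c>e|G|$, then some letter with label $c$ occurs more than $e$ times, and we can move these copies to the right end of the word. Hence $w$ lies in the image of $U_c$. The vector space spanned by the generating orbits is therefore a finitely generated graded module over $\QQ[U_c\mid c\in\cC]$. The kernel of $U_c$ is a finitely generated submodule killed by $U_c$, so $n_c$ is bounded on it. Thus $U_c$ is injective once $n_c$ is large, whatever the other multiplicities.

Let $\cC_0\subset\cC$ be such that the conjugates of the $x_c$, $c\in\cC_0$, generate $G$. Let $U$ be the group with generators $G\times\cC_0$ and the relations above. It is obtained from the corresponding monoid by inverting the central element $\mathbf u=\prod_{u\in G\times\cC_0}u^e$. The map $\partial\colon U\to G$ is a central extension, and $U^{\rm ab}=\ZZ^{\cC_0}$. So $U'\cap\ker\partial$ is a quotient of $M$, and $|U'|\le|\tG'|$. Since $\tilde\partial$ maps $U'$ onto $\tG'$, we obtain
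\begin{equation}\label{eq:U}
U\cong\tG\times_A\ZZ^{\cC_0}.
\end{equation}

For injectivity, invert $\mathbf u$ in the whole monoid. A letter $(h,c)$ equals $l(1,c)l^{-1}$ for any $l\in U$ with $\partial l=h$, and elements of $U$ can be moved to the left past any letter. So every word can be written as $l\prod_{c\notin\cC_0}(1,c)^{n_c}$, with $l\in U$ and the product in a fixed order. By \eqref{eq:U}, the element $l$ is determined by $\tilde\partial w$ and the multiplicities. Hence two words with the same invariants become equal after multiplication by a power of $\mathbf u$. If they are generating and the $n_c$ with $c\in\cC_0$ are large, we may cancel this power.

For surjectivity, choose the letters with labels outside $\cC_0$ arbitrarily. For each of the finitely many $l\in U$ with multiplicities in $[0,e)$, some $l\mathbf u^k$ is represented by a generating word. We conclude by \eqref{eq:U}, appending powers $u^e$ as needed. There are finitely many choices of $\cC_0$, so one $n_0$ works for all of them.
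\end{proof}

Return to the set $Y$ of \eqref{eq:Y}, and assume that $\bar x_1\cdots\bar x_n\bar x_\infty=1$. Translating the $h_i$, we may assume that conjugate $x_i$ are equal. Call a set $I$ of indices \emph{large} if $G$ is generated by the conjugacy classes that contain $x_i$ for at least $n_*$ indices $i\in I$. Here $n_*$ is a sufficiently large constant depending on $G$.

For a tuple $\bchi=(\chi_i)$ of characters of $A$, consider the function $\prod\chi_i(h_i)$ on $Y$. The braid $\gamma_{ij}$ multiplies $\bar h_i$ by $\bar x_j$ and $\bar h_j$ by $\bar x_i$, and fixes the other $\bar h_k$. So, replacing the function by its inverse if the conventions require it, it spans a line on which $P_n$ acts by the character
\[ \rho_{\bchi}(\gamma_{ij})=\chi_i(x_j)\chi_j(x_i). \]
In particular, the functions
\[ \eta_k=\prod_{i\,:\,\xi_k(x_i)=-1}\xi_k(h_i),\qquad 1\le k\le r, \]
are invariant under $P_n$. Let $\theta_i$ be the automorphism $h_i\mapsto h_ix_i$ of the $P_n$-set $Y$. It changes a marking but not the underlying cover.

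\begin{proposition}\label{prop:orbits}
Suppose that $\{1,\dots,n\}$ is large. Then $(\tilde\partial,\eta_1,\dots,\eta_r)$ takes all $2^r|M|$ possible values on $Y$, and its fibres are the $P_n$-orbits. The group generated by the $\theta_i$ acts transitively on the orbits with a given value of $\tilde\partial$.
\end{proposition}

\begin{proof}
Regard $Y$ as a covering of $\PConf_n(\CC)$. Let $\Omega$ be the set of its connected components with a given value of $\tilde\partial$. Let $\mathfrak S$ be the group of permutations of the indices that preserve $i\mapsto x_i$. By Lemma~\ref{lem:CP}, the set $\Omega$ is non-empty and $\mathfrak S$ acts transitively on it.

Let $D$ be a set of indices of size bounded in terms of $G$. Apply Lemma~\ref{lem:CP} again, giving each index in $D$ its own label. We find that the pointwise stabiliser of $D$ in $\mathfrak S$ is still transitive on $\Omega$. This stabiliser commutes with the permutations of $D$ and with the $\theta_i$ for $i\in D$. So a product of these operators that fixes one element of $\Omega$ fixes them all. The lemma also lets us place $D$ first, choose its letters freely, and complete the word so that it lies in a member of $\Omega$. We use this in two ways.

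First, suppose that $x_i=x_j$, and take $D=\{i,j\}$ with two equal letters. The half-twist sends $((h,x),(h,x))$ to $((hx,x),(h,x))$ and exchanges the indices. Hence the transposition $(ij)$ acts on $\Omega$ as $\theta_j$, and by symmetry as $\theta_i$. So $\theta_i$ depends only on $x_i$, and the $\theta_i$ give a transitive action on $\Omega$ of the free abelian group $F$ on the classes that occur. The classes that occur at least twice act with order at most $2$.

Second, the full twist of the points of $D$ sends $h_i$ to $g_Dh_ix_i^{-1}$ for $i\in D$, where $g_D=\prod_{i\in D}g_i$. So $\prod_{i\in D}\theta_i$ acts trivially whenever the letters of $D$ can be chosen with $g_D=1$. Let $\cC_0$ be the set of classes occurring at least $n_*$ times. Consider the elements of $\ker(F\to A)$ whose entries lie in $[n_0,n_0+2e]$ on $\cC_0$ and in $\{0,1\}$ elsewhere. By Lemma~\ref{lem:CP}, each is the multiplicity vector of such a set $D$. They generate the kernel, because $\cC_0$ generates $A$.

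The action therefore factors through $A/A^2$, and $|\Omega|\le2^r$. Finally, $\theta_i$ multiplies $\eta_k$ by $\xi_k(x_i)$. So $(\eta_k)$ maps $\Omega$ onto $\{\pm1\}^r$, and this map is a bijection.
\end{proof}

\begin{proposition}\label{prop:three}
Let $\{1,\dots,n\}=W\sqcup I_1\sqcup I_2\sqcup I_3$, where $I_1$, $I_2$ and $I_3$ are large. Let $\rho$ be an irreducible constituent of $\CC[Y]$ such that $\rho(\gamma_{ij})=1$ whenever $i$ and $j$ lie in two different sets $I_k$. Then $\rho=\rho_{\bchi}$ for some $\bchi$ supported on $W$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the fundamental group of the space of $(t_i)\in\CC^n$ in which only points from different sets $I_k$ may coincide. It is the quotient of $P_n$ by the normal closure of the corresponding $\gamma_{ij}$, so $\rho$ factors through it. Forgetting the points outside $W$ gives an exact sequence
\[ 1\to\Pi_1\times\Pi_2\times\Pi_3\to\Pi\to P_W\to1, \]
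where $\Pi_k$ is the pure braid group of $I_k$ in the plane punctured at $W$. Choose a connected component $Z$ of the covering such that $\rho$ has a non-zero vector fixed by $\pi_1(Z)$. Let $\Theta$ be the image of $\pi_1(Z)$ in $\Pi$.

Call a set $D$ of indices a \emph{cluster} if there is a point of $Z$ at which the points of $D$ lie in a small disc that contains no others, the cover is trivial over the boundary of the disc, and the cover is connected over its complement. For every $k$ and every $j\notin I_k$, there is a cluster $D$ with $j\in D\subset\{j\}\cup I_k$. Indeed, by Lemma~\ref{lem:CP} we can choose $D$ and its letters with $g_D=1$. We can then choose the remaining letters so that they generate $G$ and give the value of $\tilde\partial$ on $Z$. By Proposition~\ref{prop:orbits}, a change of markings brings this point into $Z$.

At such a point, the cover is glued from a cover of the disc and a cover branched only at the points outside $D$. Let $F_D$ be the fundamental group of the plane punctured at the latter points, and let $\phi_D\colon F_D\to G$ be the monodromy, which is surjective. Translating the disc along a loop $\gamma\in F_D$ gives a pure braid $p_D(\gamma)$. This motion changes only the gluing, and changes it by $\phi_D(\gamma)$. Hence
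\begin{equation}\label{eq:push}
\phi_D(\gamma)=1\quad\Longrightarrow\quad p_D(\gamma)\in\pi_1(Z).
\end{equation}

We first show that $\rho$ is a character. Take $j\in I_1$ and a cluster with $j\in D\subset\{j\}\cup I_2$. As $I_3$ is large, any $\gamma\in F_D$ can be brought into $\ker\phi_D$ by multiplying it by conjugates of loops around points of $I_3$. The image of $p_D(\gamma)$ then lies in $\Theta\cap(\Pi_1\times\Pi_2)$. Its first coordinate is the motion of $t_j$ along $\gamma$, which the correction does not affect. The motions of $t_j$ form a normal subgroup of $\Pi$, so the choice of base point does not matter. These subgroups generate $\Pi_1$ as $j$ varies. Thus $\Theta\cap(\Pi_1\times\Pi_2)$ surjects onto $\Pi_1$, and so does $\Theta\cap(\Pi_1\times\Pi_3)$. Taking commutators gives $\Pi_1'\subset\Theta$, and likewise $\Pi_2',\Pi_3'\subset\Theta$. The same construction with $j\in W$ shows that $\Theta$ surjects onto $P_W$.

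The abelianisation of $\prod\Pi_k$ is detected by linking numbers, so it is central in $\Pi/\prod\Pi_k'$. It follows that $\Theta$ is normal in $\Pi$, with abelian quotient. Hence $\rho$ is a character that is trivial on $\Theta$.

Write $e_{ij}=\rho(\gamma_{ij})$. By \eqref{eq:push}, the character $\rho\circ p_D$ factors through $\phi_D$. So for each cluster $D$ there is a character $\chi_D$ of $A$ with
\begin{equation}\label{eq:cluster}
\prod_{i\in D}e_{il}=\chi_D(x_l)\qquad\text{for all }l\notin D.
\end{equation}
Take $j\in I_1$ and $j\in D\subset\{j\}\cup I_2$. The indices $l\in I_3$ show that $\chi_D=1$, and then the indices $l\in I_1\setminus\{j\}$ give $e_{jl}=1$. By symmetry, $e_{jl}=1$ for all $j,l\notin W$.

Now take $j\in W$, and two clusters containing $j$, one in $\{j\}\cup I_1$ and one in $\{j\}\cup I_2$. Their characters agree on the $x_l$ with $l\in I_3$, so they are equal, say to $\chi_j$. Then $e_{jl}=\chi_j(x_l)$ for all $l\notin W$. For $l\in W\setminus\{j\}$, equation \eqref{eq:cluster} and the relation $\prod_{i\in D}\bar x_i=1$ give $e_{jl}\,\chi_l(x_j)^{-1}=\chi_j(x_l)$. Hence $\rho=\rho_{\bchi}$.
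\end{proof}

Say that a pair $\{i,j\}$ is \emph{ramified} for $\rho$ if $\rho(\gamma_{ij})\ne1$. Let $\cB_H\subset\cA_H$ be the sum of the geometric constituents on $\PConf_n$ for which some set of at most $s$ indices meets every ramified pair. This condition is preserved by Frobenius and by $G^n\rtimes S_n$. So $\cB_H$ is a direct summand of $\cA_H$ on $\cX_n$.

\begin{corollary}\label{cor:trace}
There is a $\delta>0$, depending only on $G$, such that if $m$ is $\lambda$-rich and $1\le s\le\delta\lambda$, then the trace of Frobenius on $\cB_H$ at $m$ is $b_H(m)$.
\end{corollary}

\begin{proof}
We may assume that $m$ is balanced. If $\delta$ is small, the complement of any $2s$ indices splits into three large sets. By Proposition~\ref{prop:three}, the constituents of $\cB_H$ are the $\rho_{\bchi}$ with support of size at most $s$. These characters are distinct, as one sees by evaluating two of them on the $\gamma_{ij}$ with $j$ outside both supports.

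The function attached to $\bchi$ vanishes nowhere. So the $\rho_{\bchi}$-isotypic component is the product of this function with the space of invariants. By Proposition~\ref{prop:orbits}, the space of invariants is $\CC[\cT_m]\otimes\bigotimes_k(\CC\oplus\CC\eta_k)$. The trace of Frobenius on it is the factor in front of the sum in \eqref{eq:model}.

Frobenius permutes the isotypic components. It fixes the one for $\bchi$ exactly when $\bchi$ is constant, say equal to $\chi_v$, on the points above each place $v$. It then acts on the corresponding line by $\prod\chi_v(f_v)^{\pm1}$. Summing over these $\bchi$ gives the sum in \eqref{eq:model}.
\end{proof}

\section{Hurwitz spaces for the Cauchy--Schwarz inequality}\label{sec:cs}

We now show that $a_H-b_H$ does not correlate with products. In the sums below, $m_k$ runs over the data of a given degree $\bn_k$, and $n$ is the total degree.

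\begin{theorem}\label{thm:bilinear}
There are $q_0$ and $0<\delta<1$, depending only on $G$, with the following property. Let $q\ge q_0$, let $1\le s\le\delta\lambda$, and let the $\alpha_k$ be arbitrary functions with $|\alpha_k|\le1$.
\begin{enumerate}
\item If $\bn_1$, $\bn_2$ and $\bn_3$ are $\lambda$-rich, then
\[ \sum_{m_1,m_2,m_3}\Big(\prod_{k=1}^3\mu(m_k)\alpha_k(m_k)\Big)(a_H-b_H)(m_1m_2m_3)\ll n^Cq^{n-s/8}. \]
\item If $\bn_1$ is $\lambda$-rich and $\bn_0$ is arbitrary, then
\[ \sum_{m_0,m_1}\mu(m_0)\mu(m_1)\,\alpha_0(m_0)\,(a_H-b_H)(m_0m_1)\ll n^Cq^{n-s/8}. \]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\cF$ be the complement of $\cB_H$ in $\cA_H$. By Corollary~\ref{cor:trace}, its trace function is $a_H-b_H$.

\emph{Splitting the sheaf.} For (1), pull $\cF$ back to the stack on which the points are coloured $1$, $2$ and $3$. Say that a constituent \emph{links} the colour $k$ if no set of at most $s/2$ indices meets all its ramified pairs that have exactly one point of colour $k$. Every constituent of $\cF$ links colour $1$ or colour $2$. Otherwise, take $W$ to be the union of the two exceptional sets; Proposition~\ref{prop:three} would put the constituent in $\cB_H$.

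Let $\cF_1$ be the sum of the constituents that link colour $1$, and let $\cF_2$ be the sum of the others. These sheaves descend to the coloured stack over $\FF_q$, just as $\cB_H$ does. We bound the contribution of the trace function $F$ of $\cF_1$. The argument for $\cF_2$ is the same, with colours $1$ and $2$ exchanged.

\emph{Removing the weights.} Write $m$ for $m_1$ and $l$ for the coloured datum $m_2m_3$. By two applications of the Cauchy--Schwarz inequality and Lemma~\ref{lem:mass}, the contribution of $F$ is $\ll n^Cq^{n/2}\,\Xi^{1/4}$, where
\[ \Xi=\sum_{m,m',l,l'}\mu(m)\mu(m')\mu(l)\mu(l')\,F(ml)\,\overline{F(ml')}\,\overline{F(m'l)}\,F(m'l'). \]
It is enough to prove that $\Xi\ll n^Cq^{2n-s/2}$.

Call a point \emph{shared} if it belongs to both $m$ and $m'$, or to both $l$ and $l'$. Let $\Xi_k$ be the part of $\Xi$ with $k$ shared geometric points. The union of the four supports is then a point of $\Conf_{2n-k}$. Summing first over the quadruples with a given union, we see that $\Xi_k$ is the sum over $\Conf_{2n-k}(\FF_q)$ of the trace function of a lisse sheaf with finite monodromy. This sheaf is the direct image of $\cF_1\otimes\cF_1^\vee\otimes\cF_1^\vee\otimes\cF_1$ from the stack of quadruples. Let $V$ be the corresponding representation of $B_{2n-k}$.

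\emph{The rack.} Since $\cA_H$ is self-dual, $V$ and its dual are summands of the representation obtained in the same way from $\cA_H^{\otimes4}$. This is the permutation representation on isomorphism classes of the following objects: four $H$-covers marked at infinity, local $G$-torsors for the four variables, and identifications of each local torsor with the two covers in which its variable appears.

Restrict such an object to a small punctured disc around one point, with the four covers trivialised at a point of the boundary. Let $Q$ be the set of all possible isomorphism classes of these local objects, including the record of which variables contain the point and with which colours. It is a finite set that depends only on $G$ and $H$. The group $H^4$ acts on $Q$ by changing the trivialisations, and local monodromy is an equivariant map $\partial\colon Q\to H^4$. A standard system of paths identifies the global objects with a set of words in $Q^{2n-k}$, and braids act by \eqref{eq:move}.

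So Lemma~\ref{lem:vanish} applies to $V$ and its dual. The trace formula, Poincar\'e duality and Deligne's bound give
\begin{equation}\label{eq:Xi}
|\Xi_k|\le q^{2n-k}\sum_iq^{-i/2}\dim\HH^i(B_{2n-k},V^\vee).
\end{equation}
Take $q_0\ge(2C_Q)^4$. Then Lemma~\ref{lem:vanish}(1) gives $\Xi_k\ll n^Cq^{2n-k}$, which suffices for $k>s/2$. For $k\le s/2$ we check the two hypotheses of Lemma~\ref{lem:vanish}(2).

\emph{The words are saturated.} Let $w$ be one of our words. The covers are connected, so $\Lambda_w\subset H^4$ surjects onto each factor. Fix one of the four variables. For each type in a generating set, this variable has at least $\lambda/2$ unshared points of that type. Some $\Lambda_w$-orbit $O$ contains at least $\lambda/(2|Q|)$ of the corresponding letters. The sets $\partial(O)$ generate a group that is supported on the two factors in which the variable appears. This group surjects onto each of them, and its image in $A^2$ is the diagonal.

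Each factor of $H^4$ is common to exactly two variables, and the commutator of their two groups is $H'$ in that factor. So the four groups together generate a group containing $(H')^4$. Modulo $(H')^4$, the image of every letter is a product of elements of the four diagonals. Hence the four groups generate $\Lambda_w$, and $w$ is $\lambda/(2|Q|)$-saturated.

\emph{There are no invariants.} On $P_{2n-k}$, the representation $V$ is contained in a sum of tensor products $\rho_1\otimes\rho_2\otimes\rho_3\otimes\rho_4$. The factors are pulled back along the four surjections $P_{2n-k}\to P_n$ that forget points, and $\rho_1$ is an irreducible constituent of $\cF_1$. Since $\rho_1$ links colour $1$, it has a ramified pair consisting of an unshared point $i$ of $m$ and an unshared point $j$ of $l$. None of the other three factors involves both $i$ and $j$. So the normal closure of $\gamma_{ij}$ acts trivially on them. It has no non-zero fixed vector in $\rho_1$, by irreducibility. Hence $P_{2n-k}$ has no non-zero invariants in $V$ or its dual.

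If $\delta$ is small enough, Lemma~\ref{lem:vanish}(2) shows that the terms of \eqref{eq:Xi} with $i<2s$ vanish. The other terms sum to $O(n^Cq^{2n-s/2})$. This proves (1).

For (2), one application of the Cauchy--Schwarz inequality reduces us to
\[ \sum_{m_0,m_1,m_1'}\mu(m_0)\mu(m_1)\mu(m_1')\,F(m_0m_1)\overline{F(m_0m_1')}\ll n^Cq^{d_0+2d_1-s/2}, \]
where $F=a_H-b_H$ and $d_0,d_1$ are the total degrees of $m_0,m_1$. We sort the terms by the set $W$ of points shared by $m_1$ and $m_1'$, and argue as before with two covers in place of four. Suppose that $|W|\le s/2$. The words are saturated, because the unshared points of $m_1$ and $m_1'$ give the groups $H\times1$ and $1\times H$.

It remains to exclude invariants. Split the unshared points of $m_1$ into three large sets, and add the points of $m_0$ to one of them. By Proposition~\ref{prop:three}, every constituent of $\cF$ has a ramified pair that contains an unshared point of $m_1$. This point does not appear in the second factor, so there are no invariants.
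\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $m_S$ denote a datum with support $S\setminus\{\infty\}$ and components in $\Sigma$. Let $\Sigma(\bn)$ be the set of data $m$, supported outside $S$, whose components are ramified and lie in $\Sigma$, and for which $\phi_\infty$, $m_S$ and $m$ together have degree $\bn$ in the non-trivial types. Summing over $\phi_\infty\in\Sigma_\infty$, over $m_S$ and over $m\in\Sigma(\bn)$, the definitions give
\begin{equation}\label{eq:sums}
\begin{aligned}
N(\bn,\Sigma)&=\sum\mu(m_Sm)\,a_G(m_Sm),\\
N^{\rm loc}(\bn,\Sigma)&=\frac{h(G)}{h(A)}\sum\mu(m_Sm)\,\mathbf 1_{\omega_G(m_Sm)=1}\,a_A(m_Sm).
\end{aligned}
\end{equation}
For the second formula, note that $\mu\,a_A$ equals $|G'|^{-\#(m_Sm)}$ if the local homomorphisms lift a global $\psi$ that is unramified elsewhere, and is zero otherwise. Such a $\psi$ is unique, and it is an $A$-extension because the types that occur generate $G$.

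There are $O(1)$ choices of $\phi_\infty$ and $m_S$, and we fix one. We may assume that $n$ is large. Let $\cC_0$ be the generating set of types in the theorem, and put
\[ s=2\lceil(\log n)^2\rceil,\qquad\lambda=(\log n)^3. \]
Since $E(\bn,\Sigma)\gg q^nn^{-C}$, any error of size $n^Cq^n2^{-s/8}$ is negligible.

Theorem~\ref{thm:bilinear}(1) applies to data that split into three rich parts. To discard the others we need an upper bound, which we obtain from Brun's pure sieve.

\begin{lemma}\label{lem:sieve}
Suppose that $\cC_0$ generates $G$ and that $n_c\ge n^\kappa$ for $c\in\cC_0$. Then for every specification $\Sigma$, with no assumption on its density,
\[ \sum_{m\in\Sigma(\bn)}\mu(m)\,a_H(m_Sm)\ll E(\bn,\Sigma)(\log n)^C. \]
\end{lemma}

\begin{proof}
Enlarge $\Sigma(\bn)$ by allowing the components with type in $\cC_0$ to be arbitrary. Call such a component \emph{bad} if it does not lie in $\Sigma$ and has degree at most $n_c/(2s)$, where $c$ is its type. If $m$ has $k$ bad components, put $\nu(m)=\sum_{i\le s}(-1)^i\binom ki$. Since $s$ is even, this equals $1$ for $k=0$ and $\binom{k-1}s$ for $k\ge1$. Hence
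\[ \mathbf 1_{k=0}\le\nu(m)\le\mathbf 1_{k=0}+2^{-s}3^{\#m}. \]
Our sum is therefore at most the sum of $\mu(m)\nu(m)a_H(m_Sm)$ over the enlarged set.

Expand $\nu$ as a signed sum over sets of at most $s$ bad components. Let $m_0$ consist of such a set, the datum $m_S$, and the components with type outside $\cC_0$. The rest of $m$ runs freely over the data of a given degree, whose entries for $c\in\cC_0$ are at least $n_c/2-O(1)$. There are $O(n^C)$ possible degrees. By Theorem~\ref{thm:bilinear}(2), we may replace $a_H$ by $b_H$ with a negligible error.

Now use the upper bound for $\nu$, the bound in Lemma~\ref{lem:model}, and Lemma~\ref{lem:mass}. The term $2^{-s}3^{\#m}$ is negligible. For the term $\mathbf 1_{k=0}$, apply Lemma~\ref{lem:mass} to each type separately. For the type $c$, the function $g$ is bounded. It differs from the one defining $L_c$ only when $\deg v\le s$ or $n_c/(2s)<\deg v\le n_c$. These places change the sum $\sum g(v)/q_v$ by $O(\log\log n)$, and the lemma follows.
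\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $R=n^{\kappa/3}$. Write $m_Sm=m_1m_2m_3$, where the three parts contain the places with degrees in $[1,R]$, $(R,R^2]$ and $(R^2,\infty)$ respectively.

Suppose that one of the parts is not $\lambda$-rich. Then for some $c\in\cC_0$, there is no component of type $c$ with degree in one of the intervals $(\lambda,R]$, $(R,R^2]$, $(R^2,R^3]$. So $m$ satisfies the smaller specification in which these components are forbidden. Since $c$ is $\kappa$-dense and $R^3\le n_c$, this reduces $E(\bn,\Sigma)$ by a factor $\gg(R/\lambda)^\kappa$. By Lemma~\ref{lem:sieve}, such data contribute
\[ \ll E(\bn,\Sigma)\,n^{-\kappa^2/3}(\log n)^C \]
to each sum in \eqref{eq:sums}.

For the remaining data, Lemma~\ref{lem:model} gives
\[ a_G-\frac{h(G)}{h(A)}\mathbf 1_{\omega_G=1}\,a_A=(a_G-b_G)-\frac{h(G)}{h(A)}\mathbf 1_{\omega_G=1}\,(a_A-b_A). \]
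Expand $\mathbf 1_{\omega_G=1}$ in characters of $M/M^{q-1}$. Each character is a product of functions of $m_1$, $m_2$ and $m_3$. Once the three degrees are fixed, so is the indicator function of the range of summation. Theorem~\ref{thm:bilinear}(1) applies to each of the $O(n^C)$ triples of $\lambda$-rich degrees. The total difference between the two sums over these data is therefore negligible.
\end{proof}

\section{Proofs of Theorem~\ref{thm:exist} and Corollary~\ref{cor:hnp}}\label{sec:apps}

In this section $\phi_\infty$ and all components of $m_S$ are trivial, and $s$ is at least the total degree of $S$. For data with only large places, the model takes a simple form.

\begin{lemma}\label{lem:additive}
There are a finite abelian group $J$, killed by $e$, and maps $j\colon\Hom(\Gamma_v,G)\to J$ for $v\notin S$, with the following properties. Let $m$ be a datum whose places have degree greater than $s$, and put $j(m)=\sum_{v\in|m|}j(\phi_v)$.
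\begin{enumerate}
\item We have $b_G(m_Sm)\ge0$.
\item If $j(m)=0$, then $b_G(m_Sm)\ge1$, and $e$ divides every entry of the degree of $m$.
\item If $S=\{\infty\}$ and $e\mid\deg v$, then every pair $(x,x)$ defines a homomorphism with $j=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sum in \eqref{eq:model} equals $\prod_{w\in|m_S|}|A|\mathbf 1_{f_w=1}$, which gives (1). Let $j(\phi_v)$ record the following:
\begin{itemize}
\item the class of $\deg v$ modulo $e$, placed in a coordinate indexed by the type of $\phi_v$;
\item the elements $\bar x_v^{\,(q_v-1)/(q-1)}$ and $\omega(\phi_v)$;
\item for each $k$, the sign $(-1)^{\deg v-1}\xi_k(y_v)$ if $\xi_k(x_v)=-1$, and $1$ otherwise;
\item for each $w\in|m_S|$, the value of $\bar\phi_v$ on the local Artin symbol of the monic irreducible polynomial defining $w$.
\end{itemize}
Suppose that $j(m)=0$. Then $m_Sm$ is balanced and $\omega_G(m_Sm)=1$. The polynomial defining $w$ is a unit at each $v\in|m|$, where $\psi$ and $\bar\phi_v$ agree on inertia. So Artin reciprocity gives $f_w=1$.

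It remains to check that $\varepsilon_k=1$. The character $\xi_k\psi$ corresponds to $K(\sqrt P)$, where $P$ is the monic product of the places with $\xi_k(x_v)=-1$. For $v\mid P$, the sign $\xi_k(f_v)$ is $\xi_k(y_v)$ times the quadratic character of $P'(b)$ in the residue field at $v$. As $4\mid\deg P$, the product of these characters is the quadratic character of the discriminant of $P$. By Stickelberger's theorem, this is $\prod_{v\mid P}(-1)^{\deg v-1}$. Hence $\varepsilon_k=1$, which proves (2).

If $e\mid\deg v$, then $\deg v$ is even and $|\tG|$ divides $(q_v-1)/(q-1)$. This gives (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Take a large $d$ as in the statement, and let $\cC_0$ be the generating set of types. For each $c\in\cC_0$, choose a set $T_c\subset T$ of $\gg q^{(1-\epsilon)d}$ places of degree $d$ and type $c$ on which $j(\phi_v)$ is constant. Let each of $m_1,m_2,m_3$ run over the data consisting of $e$ places from each $T_c$, with the prescribed homomorphisms. Adjoin $m_S$ to $m_1$.

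Apply Theorem~\ref{thm:bilinear}(1) with $\lambda=d$ and $s=\lfloor\delta d\rfloor$. Here $n\le3e|G|d+O(1)$. By Lemma~\ref{lem:additive}(2), we have $b_G\ge1$ on every triple with disjoint supports. So the sum of $\mu\,b_G$ is $\gg q^{(1-\epsilon)n}$, while the error is $O(n^Cq^{n-s/8})$. If $\epsilon<\delta/(24e|G|)$, then $a_G(m_1m_2m_3)>0$ for some triple. This gives an extension as required, ramified at $3e|\cC_0|$ places of degree $d$. Different values of $d$ give different extensions.
\end{proof}

We next prove the lower bounds promised in the introduction.

\begin{proposition}\label{prop:lower}
Suppose that $\Sigma_v$ contains the trivial homomorphism for each $v\in S$. Let $\cC_0$ be a generating set of $\kappa$-dense types, and consider degrees $\bn$ supported on $\cC_0$.
\begin{enumerate}
\item There is a constant $B$, depending on $G$ and $\kappa$, such that for large $X$,
\[ \sum_{\bn\in[X,BX]^{\cC_0}}q^{-n}N(\bn,\Sigma)\gg(\log X)^{-C}\sum_{\bn\in[X,BX]^{\cC_0}}q^{-n}E(\bn,\Sigma). \]
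\item Let $S=\{\infty\}$. Suppose that, for each $c\in\cC_0$ and each large $d$ divisible by $e$, there are at least $\kappa q^d/d$ places of degree $d$ at which $\Sigma_v$ contains a pair $(x,x)$ with $x\in c$. Suppose also that $n$ is large, and that $e\mid n_c$ and $n_c\ge\kappa n$ for $c\in\cC_0$. Then $N(\bn,\Sigma)\gg E(\bn,\Sigma)(\log n)^{-C}$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (2), put $X=\kappa n$. Define $s$, $\lambda$ and $R$ as in Section~\ref{sec:proof}, with $X$ in place of $n$. In the first sum of \eqref{eq:sums}, keep only the data $m$ whose places have degree greater than $s$ and whose three parts are $\lambda$-rich. By Theorem~\ref{thm:bilinear}(1) and Lemma~\ref{lem:additive}, it suffices to bound from below the $\mu$-mass of such data with $j(m)=0$.

Consider the data $m^\flat$ with components in $\Sigma$, types in $\cC_0$, and places of degree in $(s,X/\log X]$. Weight each by $\mu(m^\flat)$ divided by $\prod_{v\in|m^\flat|}q_v$. The total weight is an Euler product, and is
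\[ \gg(\log X)^{-C}\prod_{c\in\cC_0}\exp L_c(X). \]
Normalise the weights to a probability measure, under which the places are independent. The expected total degree is $O(X/\log X)$, so the total degree is at most $X/2$ with probability $1-o(1)$. By $\kappa$-density, the three parts are $\lambda$-rich with probability $1-o(1)$.

For each element of $J$, count the components on which $j$ takes that value. The joint law of these counts differs from that of independent Poisson variables by $O(\sum_{\deg v>s}q_v^{-2})=o(1)$ in total variation. The probability that a Poisson variable is divisible by $e$ is bounded below, uniformly in its mean. So $j(m^\flat)=0$ with probability $\gg1$. We keep only the $m^\flat$ with these three properties.

For (1), choose $B_0$ such that $L_c(B_0X)-L_c(X)\ge1$ for all $c\in\cC_0$. Some value of $j$ accounts for at least $1/|J|$ of this difference. For each $c$, adjoin to $m^\flat$ any $e$ components of type $c$ with this value and with degrees in $(X,B_0X]$. These choices have total weight $\gg1$. The sum on the right of (1) is $\ll\prod\exp L_c(X)$, so (1) follows with $B=eB_0+1$.

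For (2), adjoin for each $c$ one component $(x,x)$ of type $c$ that brings the degree up to $n_c$. Its degree $d$ is at least $X/2$ and is divisible by $e$. So there are $\gg q^d/n$ choices, and $j$ remains zero by Lemma~\ref{lem:additive}(3). Summing over $m^\flat$ gives (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hnp}]
Take $S=\{\infty\}$. For $v\in T$, let $\Sigma_v^\beta$ consist of the homomorphisms on whose image $\beta$ vanishes. For $v\notin T$, let it consist of the unramified homomorphisms. Since $\HH^3(D,\ZZ)=0$ for cyclic $D$, this is a specification, and it allows all pairs $(x,x)$ at the places of $T$ of degree divisible by $e$. So Lemma~\ref{lem:sieve} and Proposition~\ref{prop:lower}(2) apply for a small $\kappa$. They give
\[ \frac{N(\bn,\Sigma^\beta)}{N(\bn,\Sigma^0)}=(\log n)^{O(1)}\,\frac{E(\bn,\Sigma^\beta)}{E(\bn,\Sigma^0)}. \]
Passing from $\Sigma^0$ to $\Sigma^\beta$ decreases $\sum_cL_c(n_c)$ by $(\tau\Delta(\beta)+o(1))\log n$. This gives the stated proportion. If $\Delta(\beta)=0$, then $\beta$ vanishes on every possible decomposition group, so it lies in \eqref{eq:tate} for every $G$-extension. The last assertion now follows from Tate's theorem.
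\end{proof}

\end{document}
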